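# Minimal Embeddings of Exotic Spheres.

Claude

*Autonomous unpublished manuscript*

## §0. Introduction.

Which closed manifolds occur as embedded minimal submanifolds of a round sphere? Every surface does, by work of Lawson [10] and of Karpukhin, Kusner, McGrath and Stern [8]. In higher dimensions little is known; see [4] and [17] for the case of hypersurfaces. Exotic spheres are a natural test, since only the smooth structure can get in the way.

The usual source of examples is the method of Hsiang and Lawson [6], which turns an invariant minimal submanifold into a solution of a smaller problem on the orbit space. Hsiang, Hsiang and Sterling [5] used it in 1985 to construct minimal *immersions*, of codimension two, of the Kervaire spheres. These have dimension $4j+1$. Their reduced problem is an ordinary differential equation, but by [15] no other exotic sphere has an action of cohomogeneity one. For exotic spheres of dimension $4j-1$, and in particular for Milnor's 7-spheres, no minimal embedding or immersion in a round sphere seems to have been known, in any codimension.

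We prove here that *every homotopy sphere of dimension $n=4j-1\ge 7$ which bounds a parallelizable manifold has infinitely many non-congruent minimal embeddings in the round sphere $S^{n+4}$* (Theorem 5.2). Thus all 28 oriented homotopy 7-spheres are embedded minimal submanifolds of $S^{11}$, and all 992 oriented homotopy 11-spheres are embedded minimal submanifolds of $S^{15}$.

In §1 we start from a Brieskorn manifold whose exponents are all close to a large number $N$. Its quotient by a circle is a complex hypersurface, hence calibrated, and so the manifold is minimal up to an error of order $1/N$. There are two difficulties in removing this error.

The first is that the curvature is of order $N$, while the quotient by the full symmetry group collapses to a tropical hyperplane, as in Mikhalkin [12]. In §2 we show that the Jacobi operator can nevertheless be inverted, modulo its kernel, with a loss of only $N^\epsilon$. One step adapts the compactness method of Avellaneda and Lin [1].

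The second is that the leading error lies in this kernel. We cancel it by moving the manifold a distance of order $N^{-1/2}$ into one more complex dimension, along a Laplace eigenfunction constructed in §3. In §4 we balance the two effects by varying three parameters, in the manner of Kapouleas [7].

In §5 we identify the smooth structures, following an idea which Liu, Sano and Tasin [11] used for a different family of exponents. The last section lists what remains open.

## §1. The Approximate Solutions.

Let $k\ge3$ and $n=2k-3$, and let $S$ be the unit sphere in $\mathbf C^k$. The Brieskorn manifold $\Sigma(a_1,\dots,a_k)$ is the $n$-manifold $\{\sum z_i^{a_i}=0\}\cap S$. The analytic part of the paper proves the following.

**Theorem 1.1.** *There is an $\epsilon_k>0$ with the following property. Let $\alpha_1,\alpha_2$ be odd positive integers with $|\alpha_2/\alpha_1-1|<\epsilon_k$. Then for every sufficiently large even $N$, the manifold $\Sigma(N+\alpha_1,N+\alpha_2,N,\dots,N)$ has a minimal embedding in the unit sphere $S^{n+4}$, of volume comparable to $N$.*

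Fix $\alpha_1,\alpha_2$, and let $A=(A_1,A_2)$ range over a compact subset of $(0,\infty)^2$. Put $\alpha_l=0$ and $A_l=1$ for $l\ge3$. Constants $c,C$ are independent of $N$ and $A$, and limits as $N\to\infty$ are uniform in $A$. We write $\operatorname{av}$ for a mean value, and $\|u\|_{L^2}^2=\operatorname{av}_M|u|^2$. Set
$$a_i=N+\alpha_i,\qquad w_i=(z_i/\sqrt{A_i})^{a_i},\qquad V=\Big\{\sum w_i=0\Big\},\qquad M=V\cap S.$$
The group $\mathbf C^*$ acts on $V$ with weights proportional to $1/a_i$, and its real part shows that $M\cong\Sigma(a_1,\dots,a_k)$. The group
$$G=\{t\in T^k\mid t_1^{a_1}=\dots=t_k^{a_k}\}$$
preserves $M$. It contains the finite group $\Gamma=\{t\mid t_i^{a_i}=1\text{ for all }i\}$ and the circle generated by $K=\sum (N/a_i)\,\partial/\partial\theta_i$.

The quotient $V/\Gamma$ is the hyperplane $P=\{\sum w_i=0\}$, on which we put $|w|=\max|w_i|$. Let $P^*$ be the part where no coordinate vanishes, with the *logarithmic metric* $\sum|dw_i/w_i|^2$. A path of bounded logarithmic length gives a path in $M$ of length $O(1/N)$.

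Let $\rho(z)=(|z_1|,\dots,|z_k|)$ and $y_i=\rho_i/\sqrt{A_i}$. The *wall* $W_{ij}\subset\rho(S)$ is the set where $y_i=y_j=\max_l y_l$. The ratios $y_l/y_i$ identify it with the cube $[0,1]^{k-2}$. Let $\Pi$ be the union of the walls, and $J$ the set where the maximum is attained at least three times. Put
$$d(z)=\frac1N+\operatorname{dist}(\rho(z),J),\qquad B(x,r)=\{z\in M\mid |\rho(z)-x|<r\}.$$
Let $D(z)$ be the intrinsic ball in $M$ with centre $z$ and radius $c\,d(z)$, for a small fixed $c$.

**Lemma 1.2.**

*(1) The Hausdorff distance between $\rho(M)$ and $\Pi$ is $O(1/N)$. For $x\in\Pi$ and $C/N\le r\le C$, the volume $|B(x,r)|$ is comparable to $Nr^{k-2}\prod_l(x_l+r)$. The part where $d\le\delta$ has volume at most $C(\delta/r)|B(x,r)|$.*

*(2) After rescaling to unit size, $D(z)$ is a graph with uniformly bounded derivatives. Where $|w_i|,|w_j|$ are the two largest and $Nd$ is large, $M$ is a graph over $M_{ij}=\{w_i+w_j=0\}\cap S$, with $m$-th derivatives $O(N^{m-1}e^{-cNd})$.*

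*(3) Let $x$ be a point of $J$ nearest to $\rho(z)$. If $h\ge0$ is $G$-invariant, then*
$$\operatorname{av}_{D(z)}h\le C\,|B(x,Cd(z))|^{-1}\int_{G\cdot D(z)}h.$$

*(4) Two points of $P^*$ whose corresponding coordinates have comparable moduli are at bounded logarithmic distance.*

*(5) If $v:M\to\mathbf C^k$ is $G$-equivariant, then $|v(z)-v(z')|\le C\sup(|v|+|\nabla v|)\,|z-z'|$.*

Proof. We have $\log(|w_l|/|w|)=a_l\log(y_l/\max y)+O(1)$. On $M$ the two largest $|w_i|$ are comparable, so $\rho(M)$ lies within $C/N$ of $\Pi$. Conversely, given a point of $W_{ij}$ with cube coordinates $\zeta_l$, take $w_l=\zeta_l^{a_l}$ and $w_i=k$, and solve for $w_j$.

Magnify by $N$ about a point of $M$, and divide $\sum w_i$ by the value of $|w|$ at that point. The resulting function has bounded derivatives. Its complex gradient has length comparable to 1, and its radial derivative is $O(1/N)$. So its differential on $TS$ is uniformly surjective, and the implicit function theorem gives (2).

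By $\Gamma$-invariance, $M$ is $C/N$-dense in $\rho^{-1}(\Pi)$. Its volume is therefore locally comparable to $N^2$ times that of the $C/N$-neighbourhood of $\rho^{-1}(\Pi)$ in $S$. This proves (1).

For (3), write $\int_{D(z)}h=\int_{G\cdot D(z)}hp$, where $p(z')$ is the Haar measure of $\{t\in G\mid tz'\in D(z)\}$. Let $|w_i|,|w_j|$ be the two largest at $z$. The condition on $t$ confines $t_i$ to an arc of length $Cd$, then $t_j$ to an arc of length $C/N$, and each other $t_l$ to an arc of length $Cd/(x_l+d)$. Hence
$$p\le C\,\frac dN\prod_{l\ne i,j}\frac d{x_l+d},$$
and (3) follows from (1).

For (4), let $|w_i|,|w_j|$ be the two largest. Move in the direction $e_i-e_j$, avoiding the zeros of $w_i$ and $w_j$, until $w_i$ is a large fixed multiple of the original $|w|$. The other coordinates can now be varied freely, with $w_j$ compensating.

Any two points of $\rho^{-1}(\Pi)$ are joined within that set by a path of length comparable to their distance. So in (5) we may assume $|z-z'|\le C/N$, and by (2) we may also assume $|z-z'|\ge c/N$. Move each $z_l$ for which $|w_l|/|w|$ is below a small constant straight to $z_l'$, with the largest coordinate compensating. Move the others as in (4). This gives a path of length $O(1/N)$ from $z$ to $tz'$, where $t\in\Gamma$ and $|t-1|\le C/N$. Since $v(tz')=tv(z')$, (5) follows. $\bullet$

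Each sheet of $M_{ij}$ converges to a great sphere, and $G$ becomes dense in the group $\{t_i^{a_i}=t_j^{a_j}\}$ which preserves $M_{ij}$. Using Hölder norms scaled to the size of $D(z)$, we put
$$\|v\|_1=\sup_z\big(|v|+\|\nabla v\|_{C^{1,1/2}(D(z))}\big),\qquad \|f\|_{-1}=\sup_z\,d(z)\,\|f\|_{C^{0,1/2}(D(z))}.$$
The second fundamental form satisfies $\|\mathrm{II}\|_{-1}\le C$, and $\operatorname{av}_M d^{-1}\le C\log N$.

We now reduce by the circle. Let $\eta=\sum|z_i|^2d\theta_i$, and let $g_K$ be the weighted Sasakian metric on $S$ (see [2]). In this metric $K$ is a unit vector orthogonal to $\ker\eta$, and on $\ker\eta$ it is the round metric divided by $\eta(K)$. It differs from the round metric by $O(1/N)$ in every $C^m$.

The quotient of $(S,g_K)$ by the circle is a Kähler orbifold, in which the image $Z$ of $M$ is a complex hypersurface. Hence $M$ is minimal for $g_K$. The $K$-invariant sections of $\mathcal N=TS|_M/TM$ are the sections of the holomorphic normal bundle of $Z$. By Simons [13], the linearized $g_K$-mean curvature on these sections is $-L$, where
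$$L=\bar\partial^*\bar\partial$$
for a suitable normalization of the norm on forms.

A $G$-invariant section $s$ of $\mathcal N$ determines the function $\sigma=N^{-1}d(\sum w_i)(s)$. Using the $\mathbf C^*$-action, we regard $\sigma$ as a function on $P$, homogeneous of degree one. On $M$, the quantities $|s|$ and $|\bar\partial s|$ are comparable to $|\sigma|/|w|$ and $|\bar\partial\sigma|/|w|$.

Let $Y_i$ be the projection to $TS$, along the real orbits of $\mathbf C^*$, of the vector field $(N/a_i)(0,\dots,z_i,\dots,0)$. Its class $\kappa_i$ in $\mathcal N$ has $\sigma=w_i$. Thus $\bar\partial\kappa_i=0$ and $\sum\kappa_i=0$.

**Lemma 1.3.** *The mean curvature of $M$ in the round metric is*
$$H=\frac{2(k-1)}N(\alpha_1\kappa_1+\alpha_2\kappa_2)+O(N^{-2}),$$
*with the error measured in $\|\cdot\|_{-1}$.*

Proof. The round component of $K$ along $\ker\eta$ is $O(1/N)$. So on $n$-planes containing $K$, the ratio of round volume to $g_K$-volume is
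$$\eta(K)^{1+(n-1)/2}+O(N^{-2})=\eta(K)^{k-1}+O(N^{-2}).$$
The error is a smooth function of the plane, and its derivatives are also $O(N^{-2})$. Taking $K$-invariant first variations gives $H=-(k-1)\nabla^\perp\eta(K)+O(N^{-2})$. Finally, $\nabla\eta(K)=-\frac2N\sum\alpha_iY_i+O(N^{-2})$. $\bullet$

## §2. The Jacobi Operator.

Call a section *symmetric* if it is invariant under $G$, complex conjugation, and permutations of $z_3,\dots,z_k$. We solve the linearized equation by a vector field with a tangential part, since a purely normal solution would have a large gradient near $J$.

**Proposition 2.1.** *Let $\epsilon>0$. For each symmetric section $f$ of $\mathcal N$ there are a symmetric section $v$ of $TS|_M$ and $\lambda\in\mathbf R^2$ such that*
$$Lv^\perp=f-\lambda_1\kappa_1-\lambda_2\kappa_2,\qquad \|v\|_1+|\lambda|\le C_\epsilon N^\epsilon\|f\|_{-1}.$$
*They can be chosen linearly in $f$ and continuously in $A$.*

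We need three lemmas. The first supplies the tangential part.

**Lemma 2.2.** *Let $s$ be invariant under $G$ and conjugation, and put $\Phi=\sup|\bar\partial s|$. There is a $T^k$-invariant function $\Psi:S\to\mathbf R^k$, linear in $s$, such that*
$$|\nabla^m\Psi|\le C_m\Phi\, d^{1-m}\quad(m\ge1),\qquad \Big|s-\sum\Psi_i\kappa_i\Big|\le C\Phi\, d.$$

Proof. *Step 1: local approximation.* On $P^*$ we have $|\bar\partial\sigma|\le C(\Phi/N)|w|\sum|dw_l/w_l|$. Let $w,w'$ be logarithmically close, and put $h(\zeta)=\sigma(w+\zeta(w'-w))$. Then $h=O(|\zeta|)$ at infinity, and
$$|h_{\bar\zeta}|\le C\,\frac\Phi N\,|w|\,(1+|\zeta|)\sum_l\frac1{|\zeta-\zeta_l|}.$$
Here the $\zeta_l$ are the zeros of the coordinates along the line, and $|\zeta_l|\ge4$. Cauchy's formula gives
$$h(\tau)-(1-\tau)h(0)-\tau h(1)=-\frac1\pi\int_{\mathbf C}\frac{\tau(\tau-1)\,h_{\bar\zeta}}{\zeta(\zeta-1)(\zeta-\tau)},$$
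which is $O(\Phi|w|/N)$ for $|\tau|\le1$.

So, up to this error, $\sigma$ is affine on every complex line in a small logarithmic polydisc about $w$. Subtract the affine function which agrees with $\sigma$ at the centre and at one boundary point of each coordinate disc. The difference is $O(\Phi|w|/N)$ on the coordinate discs, and hence on their convex hull. By homogeneity we may drop the constant term. Thus there is a $\psi\in\mathbf C^k$ with
$$\Big|\sigma-\sum\psi_lw_l\Big|\le C\Phi|w|/N$$
on a logarithmic ball of fixed radius about $w$. We call $\psi$ a *fit* at $w$.

If $|w_j|$ is comparable to $|w|$, this condition determines each $\psi_l-\psi_j$ precisely up to an error
$$O\big(\Phi|w|/(N|w_l|)\big).\tag{2.1}$$
In particular, a fit at $w$ is a fit, with a larger constant, at all points within bounded logarithmic distance.

*Step 2: the walls.* For $\zeta=(\zeta_l)_{l\ne i,j}$ in the unit polydisc, define $w^\pm\in P$ by $w_l=\zeta_l^{a_l}$ and $w_i=\pm k$. Put
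$$U(\zeta)=\frac{\sigma(w^+)-\sigma(w^-)}{2k}.$$
The corresponding points of $V$ depend holomorphically on $\zeta$, with bounded derivative. Hence $|\bar\partial U|\le C\Phi$.

Let $u_{ij}$ be the average of $U$ over the arguments of the $\zeta_l$. It is a function on the cube $W_{ij}$, and it is real by conjugation invariance. It is $C\Phi$-Lipschitz, because the radial derivative of a circular mean of $U$ is the mean of $2e^{-i\theta}U_{\bar\zeta}$.

By Lemma 1.2(4), $u_{ij}=\psi_i-\psi_j+O(\Phi/N)$ for a fit $\psi$ at any point whose coordinates have moduli comparable to those of $w^+$. Therefore $u_{ij}+u_{ji}$ and $u_{ij}+u_{jl}+u_{li}$ are $O(\Phi/N)$ wherever they are defined.

*Step 3: extension.* We construct $C\Phi$-Lipschitz functions $\Psi_i$ on $\rho(S)$ with
$$\Psi_i-\Psi_j=u_{ij}+O(\Phi/N)\quad\text{on }W_{ij}.$$
Put $\Psi_1=0$. Given the $\Psi_i$ with $i<j$, define $\Psi_j=\Psi_i-u_{ij}$ on a $1/N$-net of $\bigcup_{i<j}W_{ij}$. Two points of $W_{ij}$ and $W_{i'j}$ lie within a bounded multiple of their distance from $W_{ij}\cap W_{i'j}$. So by Step 2, this function is $C\Phi$-Lipschitz on the net. Extend it by Whitney's linear extension operator [14, Ch. VI].

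*Step 4: the error.* Take $z\in M$ with $w\in P^*$. Let $|w_j|=|w|$, and let $\psi$ be a fit at $w$. Suppose $|w_l|=e^{-g}|w|$. Increase $|w_l|$ by successive factors of $e$ until it is comparable to $|w|$, keeping the other moduli comparable to their original values.

By (2.1), the difference $\psi_l-\psi_j$ changes along the way by a geometric series, of sum $O(e^g\Phi/N)$. The final value is $u_{lj}(x')+O(\Phi/N)$, for some $x'\in W_{lj}$ with $|x'-\rho(z)|\le C(1+g)/N$. Hence
$$|(\psi_l-\psi_j)-(\Psi_l-\Psi_j)(z)|\;|w_l|\le C\Phi|w|/N.$$
Summing over $l$ gives $|s-\sum\Psi_l\kappa_l|\le C\Phi/N$, and by continuity this holds on all of $M$. It remains to mollify $\Psi$ on $S$ at scale $d$ and average over $T^k$. $\bullet$

The next lemma prevents concentration near $J$.

**Lemma 2.3.** *Let $x\in J$, $C/N\le r\le c$ and $\delta\ge1/N$. Let $\xi$ be a $G$-invariant section of $\mathcal N$ or of $\Lambda^{0,1}Z\otimes\mathcal N$, supported in $B(x,r)$. Then*
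$$\int_{d\le\delta}|\xi|^2\le C\,\delta r\int|\nabla^{0,1}\xi|^2.$$

Proof. All indices play the same role here. So it is enough to bound the integral over the set $U$ where $d\le\delta$ and $|w_1|,|w_2|\ge|w_3|\ge|w_l|$ for all $l>3$. If $U$ meets $B(x,r)$, then $|z_1|,|z_2|,|z_3|$ are bounded below on $B(x,r)$, and $\log|w_1/w_3|=O(Nr)$ there.

We work in the chart $z_3=\sqrt{A_3}$ of the quotient. Its Euclidean metric is uniformly comparable to the Kähler metric on the support of $\xi$.

First let $\xi$ be a section of $\mathcal N$, with associated function $\sigma$. Fix $z_4,\dots,z_k$ with $|w_l|\le1$. On the resulting curve $w_1+w_2$ is constant, and $\sigma$ is a function of $w_1=e^{t+i\theta}$ supported in $|t|\le CNr$. Also $|w|$ is comparable to $e^{t_+}$, where $t_+=\max(t,0)$.

Write $\sigma=e^{t_+}\sum_jh_j(t)e^{ij\theta}$. The Fourier coefficients of $e^{-t_+}(\partial_t+i\partial_\theta)\sigma$ are
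$$g_j=h_j'-(j-\mathbf 1_{t>0})h_j.$$
The factor $j-\mathbf 1_{t>0}$ never changes sign. Integrating from $+\infty$ if $j\ge1$, and from $-\infty$ if $j\le0$, we obtain
$$\sup|h_j|^2\le\Big(\int|g_j|\Big)^2\le CNr\int|g_j|^2.$$

On $U$ we have $0\le t\le CN\delta$, and the area form of the curve is comparable to $N^{-2}dt\,d\theta$. The integral of $|\bar\partial\sigma|^2/|w|^2$ along the curve is conformally invariant. This proves the inequality on each curve. Now integrate over $z_4,\dots,z_k$. The Jacobian of the projection to these variables is at most 1 everywhere and at least $c$ on $U$, so the result follows from the coarea formula.

In the other case, use the metric to identify $\Lambda^{0,1}Z$ with $T^{1,0}Z$, so that $\nabla^{0,1}$ becomes $\bar\partial$. Apply the same argument to the contractions of $\xi$ with $dz_1/z_1$, $dz_2/z_2$ and $dz_4,\dots,dz_k$. $\bullet$

**Lemma 2.4.** *Given $\epsilon>0$, there are $\theta\in(0,1)$ and $r_0,R_0>0$ with the following property. Let $x\in J$ and $R_0/N\le r\le r_0$. If $\varphi$ is a $G$-invariant $\mathcal N$-valued $(0,1)$-form with $\bar\partial\varphi=\bar\partial^*\varphi=0$ on $B(x,r)$, then*
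$$\operatorname{av}_{B(x,\theta r)}|\varphi|^2\le\theta^{-\epsilon}\operatorname{av}_{B(x,r)}|\varphi|^2.$$

Proof. Take any sequence of such forms with $r\to0$, $Nr\to\infty$ and $\operatorname{av}_{B(x,r)}|\varphi|^2=1$. It suffices to show that
$$\limsup\ \operatorname{av}_{B(x,\theta r)}|\varphi|^2\le C$$
for every $\theta<1/2$, with $C$ independent of $\theta$ and of the sequence. Magnify distances by $1/r$, and give $B(x,r)$ total measure one.

In the Bochner–Kodaira formula comparing the $\bar\partial$-Laplacian with $(\nabla^{0,1})^*\nabla^{0,1}$, the curvature term is the sum of the curvature of $\mathcal N$ and the Ricci form of $Z$. By adjunction, this sum is the ambient Ricci form, so the large curvature of $Z$ cancels. Thus for invariant cutoff functions $\omega\ge0$,
$$\operatorname{Re}\int\langle\nabla^{0,1}\varphi,\nabla^{0,1}(\omega\varphi)\rangle\le Cr^2\int\omega|\varphi|^2.\tag{2.2}$$
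It follows that $\nabla^{0,1}\varphi$ is bounded in $L^2$ on smaller balls. By Lemma 2.3, the integral of $|\varphi|^2$ over $B(x,3r/4)\cap\{d\le\delta r\}$ is $O(\delta)$.

Pass to a subsequence for which $(\Pi-x)/r$ converges to a polyhedral complex $\Pi_\infty$. By Lemma 1.2(2), over each open wall $Z$ converges locally to a flat space
$$(Q+i\mathbf R^b)\times\mathbf C^h.$$
Here $Q\subset\mathbf R^b$ is a convex polyhedron, and $\mathbf C^h$ corresponds to the coordinates for which $x_l/r$ stays bounded. By Lemma 1.2(3) and elliptic estimates, $\varphi$ subconverges smoothly there. The limit is independent of $i\mathbf R^b$, and $F=|\varphi|^2$ descends to $\Pi_\infty$. On each wall the limit measure is a positive constant times Lebesgue measure times the product of the $h$ radii.

By the bound near $J$, the term of (2.2) involving $\nabla\omega$ converges. The other term on the left is lower semicontinuous. So the left side of (2.2) is nonpositive for the limit form.

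For functions independent of $i\mathbf R^b$, the real Dirichlet forms of $\nabla^{0,1}$ and $\nabla$ are proportional. This uses integration by parts in $\mathbf C^h$ only, so there is no boundary term on $\partial Q$. We conclude that
$$\int_{\Pi_\infty}\nabla\omega\cdot\nabla F\le-2\int_{\Pi_\infty}\omega|\nabla\varphi|^2\le0.\tag{2.3}$$

For $x'\in\Pi_\infty$, let $t(x')$ be the distance to the nearest wall or face not containing $x'$. Within distance $t(x')/2$ of $x'$, the complex is a cone, and the logarithmic gradient of the density is $O(1/t(x'))$. Take $\omega$ radial in (2.3). Then the mean of $F$ on the sphere of radius $t$ about $x'$, multiplied by $e^{Ct/t(x')}$, is nondecreasing in this range. Hence the mean of $F$ on such a ball is at most $C$ times its mean on any larger one.

Within distance $Ct(x')$ of $x'$ there is a point lying on strictly more faces, obtained by moving some cube coordinates to 0 or 1. When the radius reaches $t(x')/2$, we pass to a comparable ball about that point. This costs a bounded factor, because the measure is doubling. After at most $k$ such steps the radius is bounded below, which proves the claim. $\bullet$

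Proof of Proposition 2.1. By Lemma 2.2, the symmetric kernel of $L$ is spanned by $\kappa_1$ and $\kappa_2$. Their Gram matrix is uniformly positive, as one sees on the walls $W_{13}$ and $W_{23}$. Orthogonal projection therefore defines $\lambda$, with $|\lambda|\le C\log N\,\|f\|_{-1}$. So we may assume that $f$ is orthogonal to the kernel and $\|f\|_{-1}=1$. Solve $Ls=f$, and put $\varphi=\bar\partial s$ and $\Phi=\sup|\varphi|$.

Let $B=B(x,r)$ be as in Lemma 2.4. Let $\bar\partial s'$ be the orthogonal projection of $\varphi$ onto the closure of the forms $\bar\partial\xi$, with $\xi$ invariant and supported in $B$. Then $\varphi-\bar\partial s'$ satisfies the hypotheses of Lemma 2.4.

Split $B$ into the $O(\log N)$ sets on which $d$ is comparable to a power of 2. Lemma 2.3, Lemma 1.2(1) and the Cauchy–Schwarz inequality give
$$\int|\bar\partial s'|^2=\int\langle f,s'\rangle\le\int\frac{|s'|}d\le C\log N\,|B|^{1/2}\Big(\int|\bar\partial s'|^2\Big)^{1/2}.$$
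So the root mean square $E(r)$ of $\varphi$ on $B(x,r)$ satisfies
$$E(\theta r)\le\theta^{-\epsilon/2}E(r)+C\log N.$$
Iterating, we get $E(r)\le CN^\epsilon(\|\varphi\|_{L^2}+1)$ down to scale $1/N$. Lemma 1.2(3) and the interior estimate for $\bar\partial+\bar\partial^*$ on $D(z)$ now give
$$\Phi\le CN^\epsilon(\|\varphi\|_{L^2}+1).$$

Take $\Psi$ from Lemma 2.2. After changing $s$ by a holomorphic section, we may assume that $\Psi$ vanishes at a fixed point. Then $|s|+|\Psi|\le C\Phi$, and
$$\|\varphi\|_{L^2}^2=\operatorname{av}\langle f,s\rangle\le C\Phi\log N.$$
Hence $\Phi\le CN^{3\epsilon}$.

The normal field $s''=s-\sum\Psi_i\kappa_i$ satisfies $|s''|\le C\Phi d$. Since $L\kappa_i=0$, it also satisfies $\|Ls''\|_{-1}\le C(1+\Phi)$. Schauder estimates give $\|s''\|_1\le C(1+\Phi)$. We take $v=\sum\Psi_iY_i+s''$, averaged over the permutations, and rename $\epsilon$.

Finally, fix $N$. We have constructed a right inverse of $(v,\lambda)\mapsto Lv^\perp+\sum\lambda_i\kappa_i$ for each $A$. A Neumann series extends it continuously to nearby $A$, with at most twice the norm. These right inverses can be patched by a partition of unity in $A$. $\bullet$

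## §3. An Eigenfunction on One Wall.

Since $a_1$ and $a_2$ are odd, we can define a character of $G$ by
$$\chi(t)=t_1^{(a_1+1)/2}\,t_2^{-(a_2+1)/2}.$$
Let $\mathcal F$ be the real vector space of functions $u:M\to\mathbf C$ which are invariant under permutations of $z_3,\dots,z_k$ and satisfy
$$u(tz)=\chi(t)u(z),\qquad u(\bar z)=\overline{u(z)}.$$
Let $\Delta$ be the Laplacian of the metric induced by the round one. The character confines low eigenfunctions to the wall $W_{12}$. To express this, let $\ell$ be the function
$$\frac1N\log\frac{|w_1|}{\max_{l\ge3}|w_l|},$$
truncated to take values in $[0,c_0]$ for a small constant $c_0$. It is uniformly Lipschitz, and $\ell\le Cd$.

**Lemma 3.1.** *Let $0<\beta<1$, and let $\Lambda$ be a bounded real number. If $u\in\mathcal F$ and $|\Delta u+\Lambda u|\le F/d$ for a constant $F$, then*
$$|u|\le C(F+\|u\|_{L^2})\,(\ell+1/N)^\beta.$$

Proof. Put $h=(\ell+R/N)^\beta$, with $R$ a large constant to be chosen. Let $|u|/h$ attain its maximum $Q>0$ at $z$. There are three cases.

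If $\ell(z)\ge c_0/2$, then $d(z)\ge c$. Interior estimates and Lemma 1.2(3) give $Q\le C(F+\|u\|_{L^2})$.

Suppose next that $R_1/N\le\ell(z)\le c_0/2$, where $R_1$ is large enough that $M$ is close to $M_{12}$. Choose $l$ such that $\ell_l=N^{-1}\log|w_1/w_l|$ equals $\ell$ at $z$, and put $h_l=(\ell_l+R/N)^\beta$. Then $|u|-Qh_l$ has a local maximum at $z$. We have $|\nabla\ell_l|\ge c$, and $|\Delta\ell_l|\le C$ because $H$ is bounded. For small $c_0$ it follows that at $z$
$$0\ge\Delta(|u|-Qh_l)\ge cQ(\ell+R/N)^{\beta-2}-F/d.$$
Hence $Q\le C_RF$.

Finally suppose $\ell(z)\le R_1/N$. Then $|w_l|\ge c|w|$ for some $l\ge3$. Varying only $w_1$ and $w_l$, we find a loop of bounded logarithmic length along which $w_1$ winds once around zero. It lifts to a path of length $O(1/N)$ from $z$ to $tz$, where $t\in\Gamma$, $t_1=e^{2\pi i/a_1}$ and $t_2=1$. Note that $\chi(t)\to-1$.

Multiply $u$ by a unit constant so that $u(z)>0$. Let $m$ be the supremum of $|u|$ within intrinsic distance $c/N$ of the path. Then $m\le(1+C/R)u(z)$. So the nonnegative function $m-\operatorname{Re}u$ is at most $Cu(z)/R$ at $z$, and at least $u(z)$ at $tz$. Harnack's inequality at scale $1/N$ gives
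$$u(z)\le C\big(u(z)/R+u(z)/N^2+F/N\big),$$
with $C$ independent of $R$. For large $R$ we obtain $Q\le CF$. $\bullet$

For $b>0$, let $\mu(b)$ be the first Dirichlet eigenvalue of
$$\Omega_b=\{(\zeta,z_3,\dots,z_k)\in S^n\subset\mathbf C^{k-1}\mid b|z_l|^2<|\zeta|^2\text{ for all }l\}.$$
Scaling $\zeta$ identifies these domains, so $\mu$ is smooth. Every face moves strictly inwards as $b$ increases. Domain monotonicity, together with Hadamard's formula on a smooth part of the boundary, gives $\mu'>0$.

As $b\to0$, the complement of $\Omega_b$ shrinks to a set of codimension two, so $\mu\to0$. As $b\to\infty$, the volume tends to zero, so $\mu\to\infty$. There is therefore a unique $b_*$ with $\mu(b_*)=n$.

From now on $b=A_1+A_2$. Each limiting sheet of $M$ over $W_{12}$ is isometric to $\Omega_b$, with $|\zeta|^2=|z_1|^2+|z_2|^2$.

**Proposition 3.2.** *Let $\epsilon>0$, and let $\mu_N$ be the lowest eigenvalue of $-\Delta$ on $\mathcal F$.*

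*(1) We have $\mu_N\to\mu(b)$. For large $N$ this eigenvalue is simple, and an eigenfunction $u_0$ with $\|u_0\|_{L^2}=1$ satisfies $\|u_0\|_1\le C_\epsilon N^\epsilon$.*

*(2) For $f\in\mathcal F$ there are unique $u\in\mathcal F$ orthogonal to $u_0$ and $\nu\in\mathbf R$ with $(\Delta+\mu_N)u+\nu u_0=f$. They satisfy $\|u\|_1+|\nu|\le C_\epsilon N^\epsilon\|f\|_{-1}$.*

*(3) For $i=1,2$, we have $\operatorname{av}_M\langle\operatorname{Re}\mathrm{II}(\nabla u_0,\nabla\bar u_0),\kappa_i\rangle\to A_i\,\mu'(b)$.*

Proof. Take $\beta>\max(1/2,1-\epsilon)$. By Lemma 3.1 and Schauder estimates, a normalized eigenfunction with bounded eigenvalue satisfies $|\nabla u|\le Cd^{\beta-1}$ and $\|u\|_1\le CN^{1-\beta}$. Thus neither $|u|^2$ nor $|\nabla u|^2$ concentrates near $J$. Both tend to zero on the open walls other than $W_{12}$.

Let $e$ be the phase of $z_1^{(a_1+1)/2}z_2^{-(a_2+1)/2}$. On $M_{12}$, the function $e^2$ is the phase of $-z_1/z_2$, so $\nabla e\to0$ over the open wall $W_{12}$. The function $u/e$ is $G$-invariant. It subconverges there to a real, torus-invariant eigenfunction on $\Omega_b$, which vanishes on the boundary by Lemma 3.1. Inner products are preserved in the limit.

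Conversely, $e$ times a compactly supported symmetric function on $W_{12}$ is a test function. It follows that $\mu_N\to\mu(b)$, and that the next eigenvalue stays a definite distance above $\mu_N$. This proves (1).

For (2), we have $|\nu|\le\operatorname{av}|f||u_0|\le C\|f\|_{-1}$, since $\operatorname{av}d^{\beta-1}\le C$. The spectral gap and Lemma 3.1 give
$$\|u\|_{L^2}^2\le C\operatorname{av}|f||u|\le C\|f\|_{-1}\big(\|f\|_{-1}+\|u\|_{L^2}\big).$$
Lemma 3.1 and Schauder estimates then give the bound on $\|u\|_1$.

For (3), move $M$ by the flow of $Y_i$. The derivative of $\mu_N$ is
$$\operatorname{av}_M\Big(-2\operatorname{Re}\langle\nabla_{\nabla u_0}Y_i,\nabla\bar u_0\rangle+(|\nabla u_0|^2-\mu_N|u_0|^2)\operatorname{div}_MY_i\Big).$$
By the convergence just proved, this tends to the same expression on the limiting sheet. The limiting flow replaces $A_i$ by $e^{2t}A_i$, so the limit is $2A_i\mu'(b)$.

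On the other hand, the derivative depends only on the normal part of $Y_i$. It therefore equals
$$\operatorname{av}_M\big\langle2\operatorname{Re}\mathrm{II}(\nabla u_0,\nabla\bar u_0)-(|\nabla u_0|^2-\mu_N|u_0|^2)H,\ \kappa_i\big\rangle.$$
Since $|H|\le C/N$, (3) follows. $\bullet$

## §4. Balancing.

Proof of Theorem 1.1. Let $T\ge0$ be a further bounded parameter. For a symmetric $v$ and $u\in\mathcal F$, define $\iota:M\to S^{n+4}\subset\mathbf C^k\oplus\mathbf C$ by
$$\iota=\left(\sqrt{1-\tfrac TN|u|^2}\;\frac{z+v}{|z+v|},\ \ \sqrt{\tfrac TN}\;u\right),$$
and let $g$ be the induced metric.

The mean curvature vector of $\iota$ is $\Delta_g\iota+n\iota$ (see [16]). It is orthogonal to $\iota$ and to the image of $d\iota$. Let $\mathcal H$ be the projection of its $\mathbf C^k$-component to the normal space of $M$ in $S$. If $\iota$ is $C^1$-close to the inclusion, it is therefore minimal as soon as
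$$\mathcal H=0,\qquad\Delta_gu+nu=0.\tag{4.1}$$

*The perturbation.* Put $\delta=\|v\|_1+N^{-1}\|u\|_1^2$. When $\delta$ is small,
$$\mathcal H=H-Lv^\perp-\frac TN\operatorname{Re}\mathrm{II}(\nabla u,\nabla\bar u)+\mathcal R,\tag{4.2}$$
and
$$\|\mathcal R\|_{-1}\le C\delta(\delta+1/N),\qquad\|(\Delta_g-\Delta)u\|_{-1}\le C\delta\|u\|_1.$$
The corresponding Lipschitz estimates also hold.

Indeed, these expressions are affine in $\mathrm{II}$, $\nabla^2v$ and $\nabla^2u$, with coefficients that are smooth in the tangent plane and the first-order data. The linearization in $v$ differs by $O(1/N)$ from the one for $g_K$, which is $-Lv^\perp$. At $v=0$, the vector $\mathcal H$ is exactly $(1-\frac TN|u|^2)^{1/2}g^{ab}\mathrm{II}_{ab}$, which gives the third term of (4.2).

We first solve
$$\mathcal H=\lambda_1\kappa_1+\lambda_2\kappa_2,\qquad\Delta_gu+(\mu_N+\nu)u=0,\tag{4.3}$$
with $u=u_0+u'$ and $u'$ orthogonal to $u_0$. The second equation reads
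$$(\Delta+\mu_N)u'+\nu u_0=(\Delta-\Delta_g)u-\nu u'.$$
Take $\epsilon=1/100$. Propositions 2.1 and 3.2 turn (4.3) into a fixed point problem for $(v,u',\nu)$. For large $N$, the estimates above show that the map preserves the set
$$\|v\|_1\le N^{4\epsilon-1},\qquad\|u'\|_1+|\nu|\le N^{7\epsilon-1}.$$
The new $(u',\nu)$ depends on $v$ with Lipschitz constant $O(N^{2\epsilon})$, and all the other Lipschitz constants are $O(N^{8\epsilon-1})$. So the map is a contraction for the norm $\|v\|_1+N^{-1/2}(\|u'\|_1+|\nu|)$. This gives a solution of (4.3), continuous in $(A,T)$.

*The obstruction.* Pair (4.2) with $\kappa_i$ in the metric $g_K$, so that $Lv^\perp$ drops out. The contributions of $\mathcal R$, of $u'$, and of the change of metric are $O(N^{-3/2})$. By Lemma 1.3 and Proposition 3.2(3),
$$N\operatorname{av}\langle\mathcal H,\kappa_i\rangle\ \longrightarrow\ E_i:=2(k-1)\sum_{j=1}^2\alpha_j\lim\operatorname{av}\langle\kappa_i,\kappa_j\rangle-TA_i\mu'(b).$$

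We compute the remaining limits. Over the open wall $W_{ij}$, we have $\kappa_i+\kappa_j\to0$, and the other $\kappa_l$ tend to zero. There the measure of $M$ is asymptotic to $N$ times that of a limiting sheet. With $|\zeta|^2=|z_i|^2+|z_j|^2$, this sheet is the part of $S^n$ where
$$|z_l|^2<\frac{A_l|\zeta|^2}{A_i+A_j}\quad(l\ne i,j),$$
and on it $|\kappa_i|^2=A_iA_j|\zeta|^2/(A_i+A_j)^2$.

Let $\gamma_{ij}$ be the contribution of this wall to $\lim\operatorname{av}|\kappa_i|^2$. Replace the spherical integral by a Gaussian one. Up to a positive factor common to all the walls, we find
$$\gamma_{ij}=A_iA_j\int_0^\infty y\,e^{-(A_i+A_j)y}\prod_{l\ne i,j}(1-e^{-A_ly})\,dy.$$
Put $\gamma_i=\sum_{l\ge3}\gamma_{il}$. Then
$$E_1=2(k-1)\big(\alpha_1\gamma_1+(\alpha_1-\alpha_2)\gamma_{12}\big)-TA_1\mu'(b),$$
and symmetrically for $E_2$. Moreover, $\gamma_1/A_1-\gamma_2/A_2$ is a positive multiple of
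$$\int_0^\infty y\,e^{-y}(1-e^{-y})^{k-3}\,(e^{-A_1y}-e^{-A_2y})\,dy,$$
so it has the sign of $A_2-A_1$.

*The choice of parameters.* Consider the box
$$|b-b_*|\le b_*/2,\qquad|A_1-A_2|\le b_*/4,\qquad0\le T\le C\alpha_1,$$
with $C$ large and depending only on $k$. If $\alpha_1=\alpha_2$, each of the three functions
$$\mu(b)-n,\qquad E_1/A_1-E_2/A_2,\qquad E_1/A_1+E_2/A_2$$
has strictly opposite signs on the corresponding pair of opposite faces. After dividing $T$ and the $E_i$ by $\alpha_1$, the exponents enter only through $\alpha_2/\alpha_1$. So the signs persist when $|\alpha_2/\alpha_1-1|<\epsilon_k$.

For large $N$, they also persist when we replace $\mu(b)$ by $\mu_N+\nu$ and $E_i$ by $N\operatorname{av}\langle\mathcal H,\kappa_i\rangle$. By the Poincaré–Miranda theorem, the three functions so obtained have a common zero. There $\mu_N+\nu=n$ and $\lambda=0$, so (4.1) holds.

*Embeddedness.* By Lemma 1.2(5), the map $z\mapsto(z+v)/|z+v|$ differs from the inclusion by a map whose Lipschitz constant, for the distance in $\mathbf C^k$, tends to zero. It is therefore injective, and so is $\iota$. The image of $\iota$ is a $C^2$ minimal submanifold, hence a smooth one. It is diffeomorphic to $M$, and its volume is comparable to $N$ by Lemma 1.2(1). $\bullet$

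## §5. Smooth Structures.

Now let $k\ge5$ be odd, so that $n\equiv3\pmod 4$. The oriented homotopy $n$-spheres which bound parallelizable manifolds form a finite cyclic group $bP_{n+1}$ [9]. We use two results of Brieskorn [3].

(i) If $a_1$ and $a_2$ are each coprime to all the other exponents, then $\Sigma(a_1,\dots,a_k)$ is a homotopy sphere. Its class in $bP_{n+1}$ is $\tau/8$ times a fixed generator, where
$$\tau=\sum_{0<x_i<a_i}(-1)^{\lfloor x_1/a_1+\dots+x_k/a_k\rfloor}.$$

(ii) The spheres $\Sigma(3,6j-1,2,\dots,2)$, for $j\ge1$, represent every class.

The idea of comparing large $N$ with $N=2$ through a polynomial formula for $\tau$ comes from [11].

**Lemma 5.1.** *Let $\alpha_1<\alpha_2$ be odd positive integers with $\alpha_1+2$ and $\alpha_2+2$ coprime. Put $m=\alpha_2-\alpha_1$, $p=N+\alpha_1$ and $q=N+\alpha_2$. Let $N$ run through all integers $N\ge2$ with $N\equiv2\pmod{\alpha_1\alpha_2m}$. Then $N,p,q$ are pairwise coprime, and $\tau(p,q,N,\dots,N)$ is given by one rational polynomial in $N$.*

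Proof. Coprimality follows from the congruence. Put
$$F(h)=\sum_{0<x_3,\dots,x_k<N}(-1)^{\lfloor(h+x_3+\dots+x_k)/N\rfloor}.$$
For $0\le h<N$ this is a polynomial in $(h,N)$. To see this, use induction on the number of variables and the identity
$$\sum_{0<x<N}f(h+x)=\sum_{h<i<N}f(i)-\sum_{0\le i<h}f(i),$$
which holds whenever $f(i+N)=-f(i)$.

Let $C(h)$ be the number of pairs $i,j\ge1$ with $i/p+j/q<h/N$. Thus $C(0)=0$ and $C(N)=(p-1)(q-1)/2$. Since $k$ is odd, the involution $x_i\mapsto a_i-x_i$ preserves the signs in $\tau$. Hence
$$\tau=2\sum_{h=0}^{N-1}F(h)\big(C(h+1)-C(h)\big).\tag{5.1}$$

Let $0<h<N$. The pairs with $i+j\le h$ contribute $\binom h2$ to $C(h)$. For $i+j=h+e$ with $e\ge1$, the defining inequality becomes
$$im<h\alpha_2-ep+h\alpha_1\alpha_2/N,$$
and the right side is not an integer. There are $h+e-1$ solutions if $e<h\alpha_1/N$, and none if $e>h\alpha_2/N$. In between, the number of solutions is
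$$\left\lfloor\frac{h\alpha_2-ep+c}m\right\rfloor,\qquad c=\left\lfloor\frac{h\alpha_1\alpha_2}N\right\rfloor.\tag{5.2}$$

The integer $c$ takes at most $\alpha_1\alpha_2$ values, and it determines which case occurs for each $e$. So $C(h)$ is a polynomial in $(h,N)$ once $c$ and $h\bmod m$ are fixed. On our progression, the breakpoints $\lfloor cN/\alpha_1\alpha_2\rfloor$ are affine in $N$ and constant modulo $m$. Summation by parts in (5.1) now gives a polynomial in $N$. This includes $N=2$, because the formula for the sum of a polynomial remains valid when the range is empty. $\bullet$

**Theorem 5.2.** *Let $n=4j-1\ge7$. Every homotopy $n$-sphere which bounds a parallelizable manifold has minimal embeddings in the unit sphere $S^{n+4}$ of arbitrarily large volume.*

Proof. Take $k=(n+3)/2$, and let $B$ be the order of $bP_{n+1}$. By (ii), the given sphere is $\Sigma(p,q,2,\dots,2)$ for some odd coprime $q>p\ge3$. Put $m=q-p$. For $N=2$, formulas (5.1) and (5.2) give
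$$\tau=\pm\big(4C(1)-(p-1)(q-1)\big),\qquad C(1)=\frac{(p-1)(p-3)}8+\sum_{0<t<m,\ t\text{ odd}}\Big\lfloor\frac{pt}{2m}\Big\rfloor,$$
where the sign depends only on $k$.

Adding the same multiple of $8mB$ to $p$ and $q$ keeps them odd and coprime, and does not change $\tau$ modulo $8B$. We may therefore assume that $\alpha_1=p-2$ and $\alpha_2=q-2$ satisfy $|\alpha_2/\alpha_1-1|<\epsilon_k$.

By Lemma 5.1, whenever $N-2$ is sufficiently divisible, $\tau(N+\alpha_1,N+\alpha_2,N,\dots,N)$ is congruent modulo $8B$ to its value at $N=2$. By (i), these Brieskorn manifolds are all diffeomorphic to the given sphere. Now apply Theorem 1.1 with $N\to\infty$. $\bullet$

*Example 5.3.* In dimensions 7 and 11, every homotopy sphere bounds a parallelizable manifold [9]. So Theorem 5.2 covers all 28 classes in dimension 7 and all 992 in dimension 11. The case $k=3$ of Theorem 1.1 gives infinitely many Brieskorn homology 3-spheres minimally embedded in $S^7$.

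## §6. Remaining Questions.

We do not know whether codimension four is the least possible. An exotic sphere of dimension at least seven has no smooth embedding of codimension one, while the spheres of Theorem 5.2 all embed smoothly in codimension two. Our extra coordinate is needed only to cancel the term in Lemma 1.3. A normal deformation inside $\mathbf C^k$ which breaks the circle symmetry might do the same job, but §2 would then have to be proved without that symmetry.

The method also says nothing about homotopy spheres which bound no parallelizable manifold, since these are not links of hypersurface singularities. Whether they embed minimally in some round sphere remains open.
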